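\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Lebesgue points of finite entropy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size of the set of non-Lebesgue points for weak solutions with finite entropy production of the planar eikonal equation and of one-dimensional conservation laws with convex flux. For a regular gauge $h$, this set is $\H^h$-null for every solution if and only if $\int_0 \sqrt{h(r)/r}\,\frac{dr}{r}<\infty$. In particular there are solutions, including limits of sequences with bounded Aviles--Giga energy, for which the points that are neither Lebesgue points nor jump points form a set of non-$\sigma$-finite length. This disproves the Lebesgue point conjecture of De Lellis and Otto.
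\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note is about the Lebesgue points of bounded weak solutions to two first order equations on an open set $\Omega\subset\R^2$, whose points we write as $z=(t,x)$. The first is the conservation law
\begin{equation}\label{e:B}\tag{B}
\partial_t u+\partial_x f(u)=0,\qquad f\in C^2(\R),\quad f''>0,
\end{equation}
modelled on Burgers' equation. The second is the eikonal equation $|\nabla\phi|=1$, written for $m=\nabla^\perp\phi:=(\partial_x\phi,-\partial_t\phi)$:
\begin{equation}\label{e:E}\tag{E}
|m|=1,\qquad \dv m=0 .
\end{equation}
The problem originates in the calculus of variations. Consider the Aviles--Giga energies
\[
AG_\lambda(\phi)=\int \Big(\lambda|\nabla^2\phi|^2+\lambda^{-1}\big(1-|\nabla\phi|^2\big)^2\Big).
\]
As $\lambda\downarrow0$, limits of sequences with bounded energy solve \eqref{e:E} and produce a finite amount of entropy, of either sign \cite{JP}. They need not have bounded variation \cite{ADM}, and one would like to know how much of the structure of $BV$ functions they retain. We use the kinetic description of this class.

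\begin{definition}\label{d:solution}
For $v\in\R$ set
\[
\chi_v=\mathbf 1_{\{u>v\}},\ \ \xi(v)=(1,f'(v))\ \ \text{for \eqref{e:B}},\qquad
\chi_v=\mathbf 1_{\{m\cdot e^{iv}>0\}},\ \ \xi(v)=e^{iv}\ \ \text{for \eqref{e:E}}.
\]
A bounded weak solution is a \emph{finite entropy solution} if there is a locally finite signed measure $\mu$ on $\Omega\times\R$, $2\pi$-periodic in $v$ in the case of \eqref{e:E}, such that
\begin{equation}\label{e:kinetic}
\xi(v)\cdot\nabla_z\chi_v=\partial_v\mu\qquad\text{in }\mathcal D'(\Omega\times\R).
\end{equation}
\end{definition}

We call $z$ a \emph{Lebesgue point} if the rescalings $u(z+r\,\cdot)$ converge in $L^1(B_1)$ to a constant as $r\downarrow0$. We call it a \emph{jump point} if they converge to a function which takes two different constant values on two complementary half discs. The same terms are used for $m$. The basic structure theorem is due to De Lellis and Otto \cite{DO}; its counterpart for conservation laws is in \cite{DOW}.

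\begin{theorem}[\cite{DO}]\label{t:DO}
For every finite entropy solution of \eqref{e:E} there is a rectifiable set $J$, $\sigma$-finite for $\H^1$, such that $\H^1$-a.e.\ point of $J$ is a jump point and
\begin{equation}\label{e:VMO}
\lim_{r\downarrow0}\fint_{B_r(z)}\Big|m-\fint_{B_r(z)}m\Big|=0\qquad\text{for $\H^1$-a.e.\ }z\notin J .
\end{equation}
\end{theorem}

For $BV$ functions the Federer--Vol'pert theorem gives more: $\H^1$-a.e.\ point outside $J$ is a Lebesgue point. De Lellis and Otto conjectured that \eqref{e:VMO} can be improved in the same way \cite[Conjecture 1]{DO}, and the question for Burgers' equation is the starting point of \cite{LO}. The best results known to us say that the non-Lebesgue points have codimension at least one. This was proved by Lamy and Otto for Burgers' equation \cite{LO}, by Marconi for conservation laws in several dimensions \cite{Mar1}, and by Lamy and Marconi for \eqref{e:E} \cite{LM}. We show that the conjecture is false.

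\begin{theorem}\label{t:main}
Each of the equations \eqref{e:B} and \eqref{e:E} has a finite entropy solution on $\R^2$ with the following property. There is a compact set $K$ which is not $\sigma$-finite for $\H^1$ and contains neither Lebesgue points nor jump points.

For \eqref{e:E} the solution can be taken of the form $\nabla^\perp\phi$, where on any given disc $\phi$ is the $W^{1,3}$ limit of functions $\phi_\lambda$ with $\limsup_{\lambda\downarrow0}AG_\lambda(\phi_\lambda)<\infty$.
\end{theorem}

The other half of the conjecture in \cite{DO} says that the entropy production is concentrated on $J$. It was proved for Burgers' equation in \cite{Mar2}, and we do not address it.

Theorem \ref{t:main} raises the question of what should replace $\H^1$. To answer it we need finer Hausdorff measures.

\begin{definition}\label{d:gauge}
A \emph{regular gauge} is a function $h(r)=r\,g(r)^2$ on $(0,1]$, where $g$ is positive, continuous and nondecreasing, and $g(r)\le C_g\,g(r^2)$ for some constant $C_g$. We write $\H^h$ for the corresponding Hausdorff measure.
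\end{definition}

\begin{theorem}\label{t:upper}
Let $h$ be a regular gauge with
\begin{equation}\label{e:Dini}
\int_0^1\sqrt{\frac{h(r)}{r}}\;\frac{dr}{r}<\infty .
\end{equation}
Then, for every finite entropy solution of \eqref{e:B} or \eqref{e:E}, $\H^h$-a.e.\ point of $\Omega$ is a Lebesgue point.
\end{theorem}

\begin{theorem}\label{t:lower}
Let $h$ be a regular gauge for which \eqref{e:Dini} fails. Then Theorem \ref{t:main} holds with the condition $\H^h(K)>0$ in place of non-$\sigma$-finiteness.
\end{theorem}

For $h(r)=r\log^{-\beta}(e/r)$, the non-Lebesgue set is thus always negligible exactly when $\beta>2$. The case $\beta=2$ of Theorem \ref{t:lower} gives Theorem \ref{t:main}, because sets of $\sigma$-finite length are $\H^h$-null when $h(r)=o(r)$.

Finite entropy solutions belong locally to $B^{1/3}_{3,\infty}$ \cite{GP,GL}. Summing this bound over the scales gives Theorem \ref{t:upper} only with a cube root in \eqref{e:Dini}, that is for $\beta>3$. We reach the sharp exponent by the scheme which De Lellis, Chang and Mayboroda \cite{DCM}, building on Mal\'y, Swanson and Ziemer \cite{MSZ}, use for level sets of fractional Sobolev functions. They work in the product of domain and target, and cut the function off in both variables on cylinders $B_r\times(y-r^s,y+r^s)$. Each cylinder is charged to one finite measure, and slicing brings the information back to the domain. Here the measure is $|\mu|$, the height of the cylinders is dictated by the gauge, and an interaction estimate replaces their capacity estimate. The gain has a simple source: when the averages of $u$ drift across an interval, different scales use different levels $v$, and hence different parts of $\mu$.

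As in \cite{DCM}, sharpness is shown with an intermittent superposition of localized bumps. To preserve the equation we combine the bumps by maxima and minima instead of adding them. This is done in Sections \ref{s:tents} and \ref{s:lower}.

\section{Lebesgue points in the graph space and preliminaries}

We deduce Theorem \ref{t:upper} from a statement about pairs $(z,v)$. Set $I=[-A,A]$, with $A=\|u\|_\infty$, for \eqref{e:B}, and $I=[0,2\pi]$ for \eqref{e:E}.

\begin{theorem}\label{t:graph}
Consider a gauge and a solution as in Theorem \ref{t:upper}. Let $\nu$ be a finite measure with compact support in $\Omega$ such that
\begin{equation}\label{e:Frostman}
\nu(B_r(z))\le h(r)\qquad\text{for all $z$ and all } r\le1 .
\end{equation}
Then, for $\nu\times\mathcal L^1$-a.e.\ $(z,v)\in\Omega\times I$, the set $\{\chi_v=1\}$ has density $0$ or $1$ at $z$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:upper}]
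The non-Lebesgue points form a Borel set. If its $\H^h$ measure is positive, Frostman's lemma \cite[Chapter II]{Car} gives a nonzero measure $\nu$, carried by a compact subset of it, which satisfies \eqref{e:Frostman}. By Theorem \ref{t:graph} and Fubini, $\nu$-a.e.\ $z$ is a Lebesgue point of $\chi_v$ for a.e.\ $v\in I$. Since
\[
u=-A+\int_I\chi_v\,dv,\qquad\text{respectively}\qquad m=\frac12\int_I\chi_v\,e^{iv}\,dv,
\]
dominated convergence shows that such a $z$ is a Lebesgue point of the solution. This is a contradiction.
\end{proof}

\subsection{Two results on the eikonal equation}
The following facts are needed only to transfer our example from \eqref{e:B} to \eqref{e:E}. An \emph{entropy} is a map $\Phi\in C^2(\mathbb S^1;\R^2)$ with $e^{i\vartheta}\cdot\frac{d}{d\vartheta}\Phi(e^{i\vartheta})=0$.

\begin{theorem}[\cite{GL}]\label{t:GL}
A weak solution of \eqref{e:E} is a finite entropy solution if and only if $\dv\Phi(m)$ is a locally finite measure for every entropy $\Phi$.
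\end{theorem}

\begin{theorem}[\cite{CD,Pol}]\label{t:recovery}
Let $\phi$ be Lipschitz on a disc, with $|\nabla\phi|=1$ a.e.\ and $\nabla\phi\in BV$. There are $\phi_\lambda\to\phi$ in $W^{1,3}$ such that
\[
\limsup_{\lambda\downarrow0}AG_\lambda(\phi_\lambda)\le C\int_{J_{\nabla\phi}}|\nabla\phi^+-\nabla\phi^-|^3\,d\H^1,
\]
where $C$ is a universal constant.
\end{theorem}

\subsection{Sequences attached to a gauge}
The next lemma is elementary and is proved in Appendix \ref{a:sequences}.

\begin{lemma}\label{l:sequences}
Let $h(r)=rg(r)^2$ be a regular gauge.
\begin{itemize}
\item[(a)] If \eqref{e:Dini} holds, there is a nonincreasing sequence $\eps_j\in(0,1]$, $j\geq 1$, with
\[
\sum_j\eps_j<\infty,\qquad \sup_j\frac{\eps_j}{\eps_{j+1}}<\infty,\qquad h(2^{1-j})=o(2^{-j}\eps_j^2).
\]
\item[(b)] If \eqref{e:Dini} fails and $M\ge2$, there are sequences $L_j$ and $\delta_j$, $j\ge0$, with
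\begin{gather*}
L_0=1,\qquad L_{j+1}\in\{L_j,2L_j\},\qquad L_j^{-1}\le Cg(M^{-j})^2,\\
\delta_0=\tfrac1{16},\qquad \tfrac12\delta_j\le\delta_{j+1}\le\delta_j,\qquad \delta_j\to0,\qquad \sum_j\delta_j=\infty,\qquad\sum_jL_j\delta_j^3<\infty .
\end{gather*}
\end{itemize}
\end{lemma}

\section{Interaction estimate}

Suppose that two densities are present in the same small ball and that one travels faster than the other. Following them forward or backward in time, they must either overlap or be destroyed. The next estimate quantifies this. It is a localized form of Bony's interaction functional \cite{Bony}, versions of which give the Besov regularity in \cite{GP,GL}. The crossing of characteristics is also central in \cite{Mar2}.

\begin{theorem}\label{t:interaction}
For every $\Lambda\ge1$ there are constants $C_1$ and $C$ with the following property. Let $V\in\R$, $0<\kappa\le1$, $r>0$ and $R=C_1r/\kappa$. Let $\rho_i,q_i$, $i=1,2$, be measurable functions on $B_R$ with
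\begin{equation}\label{e:cones}
0\le\rho_i\le1,\qquad |q_i|\le\Lambda\rho_i,\qquad q_1\ge(V+\kappa)\rho_1,\qquad q_2\le(V-\kappa)\rho_2,
\end{equation}
and assume that $\sigma_i=\partial_t\rho_i+\partial_xq_i$ are finite measures. Then
\begin{equation}\label{e:interaction}
\min_{i=1,2}\Big(\frac1{r^2}\int_{B_r}\rho_i\Big)^2\le \frac Cr\big(|\sigma_1|+|\sigma_2|\big)(B_R)+\frac{C}{r^2}\int_{B_R}\rho_1\rho_2 .
\end{equation}
\end{theorem}

\begin{proof}
By scaling we take $r=1$. Set $\ell=1+\Lambda$ and $C_1=(5+\Lambda)\ell$. The argument below takes place in $B_{R-1}$. The conditions \eqref{e:cones} are preserved by mollification, and the integrals in \eqref{e:interaction} pass to the limit. We may therefore assume that all functions are smooth. Let
\[
\theta=\min_i\int_{B_1}\rho_i\le\pi,\qquad \Sigma=\int_{B_{R-1}}\big(|\sigma_1|+|\sigma_2|\big).
\]
If $\Sigma\ge\theta/4$, then $\theta^2\le4\pi\Sigma$ and we are done. Assume $\Sigma<\theta/4$.

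For each $i$ there is $t_i\in[-1,1]$ with $\int_{-1}^1\rho_i(t_i,x)\,dx\ge\theta/2$. Integrate the equation for $\rho_i$ over the trapezoid $\{|x|<1+\Lambda|t-t_i|\}$, with $t$ between $0$ and $t_i$. Since $|q_i|\le\Lambda\rho_i$, the flux through the slanted sides is outgoing, and we obtain
\[
\int_{-\ell}^{\ell}\rho_i(0,x)\,dx\ge\frac\theta2-\Sigma\ge\frac\theta4 .
\]
The integral of $\rho_1(0,x)\rho_2(0,y)$ over $(-\ell,\ell)^2$ is thus at least $\theta^2/16$. The reflection $(t,x)\mapsto(-t,-x)$ preserves the hypotheses and exchanges $\{x<y\}$ with $\{x>y\}$. So we may assume
\begin{equation}\label{e:initial}
\iint_{-\ell<x<y<\ell}\rho_1(0,x)\rho_2(0,y)\,dx\,dy\ge\frac{\theta^2}{32}.
\end{equation}

From now on $\rho_1,q_1,\sigma_1$ are evaluated at $(t,x)$ and $\rho_2,q_2,\sigma_2$ at $(t,y)$. The vector field $Y=(\rho_1\rho_2,\ q_1\rho_2,\ \rho_1q_2)$ in the variables $(t,x,y)$ has divergence $\sigma_1\rho_2+\rho_1\sigma_2$. We integrate over the bounded polyhedron
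\[
D=\{t>0,\quad |x|<\ell+\Lambda t,\quad 0<y-x<2\ell-2\kappa t\}.
\]
On $D$ we have $t<\ell/\kappa$ and $|x|,|y|\le(3+\Lambda)\ell/\kappa$, so $(t,x)$ and $(t,y)$ lie in $B_{R-1}$. The sections of $D$ in the $x$ and $y$ directions have length at most $2\ell$. Hence $|\int_D\dv Y|\le2\ell\Sigma$. The outward fluxes are as follows.
\begin{itemize}
\item On $\{x=\pm(\ell+\Lambda t)\}$ the flux has the sign of $(\pm q_1-\Lambda\rho_1)\rho_2\le0$.
\item On $\{y-x=2\ell-2\kappa t\}$ it has the sign of $2\kappa\rho_1\rho_2-q_1\rho_2+\rho_1q_2$, which is nonpositive by \eqref{e:cones}.
\item On $\{x=y\}$ it is the integral of $q_1\rho_2-\rho_1q_2$ in $dt\,dx$, which is at most $2\Lambda\int_{B_{R-1}}\rho_1\rho_2$.
\item On $\{t=0\}$ it is at most $-\theta^2/32$, by \eqref{e:initial}.
\end{itemize}
Therefore $\theta^2/32\le2\ell\Sigma+2\Lambda\int_{B_{R-1}}\rho_1\rho_2$.
\end{proof}

We apply the theorem to cut-offs of the solution in the variable $v$. Below, $\angle$ denotes the geodesic distance on $\mathbb S^1$.

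\begin{corollary}\label{c:cylinder}
For every finite entropy solution there are $c_*,C>0$ with the following property. Let $B_R(z)\Subset\Omega$, $v\in I$, $0<\eps\le1$ and $r=c_*\eps R$. For $k\in\{0,1\}$, let $d^k$ be the fraction of $B_r(z)$ on which $\chi_w=k$ for all $w\in(v-\eps,v+\eps)$. Then
\begin{equation}\label{e:cylinder}
\min\{d^0,d^1\}^2\le C\,\frac{|\mu|\big(B_R(z)\times(v-\eps,v+\eps)\big)}{\eps^3R}+C\,\frac{\mathcal O}{\eps^2R^2},
\end{equation}
where $\mathcal O=0$ for \eqref{e:B}, and
\[
\mathcal O=\min_\pm\big|B_R(z)\cap\{\angle(m,\pm ie^{iv})\le\eps\}\big|\qquad\text{for \eqref{e:E}}.
\]
\end{corollary}

\begin{proof}
Let $\psi_\pm\ge0$ be smooth, with integral $1$, support in $v\pm(\eps/2,\eps)$, and $|\psi_\pm'|\le C\eps^{-2}$. Define
\[
X_1=\int\psi_+(w)\,\xi(w)\,\chi_w\,dw,\qquad X_2=\int\psi_-(w)\,\xi(w)\,(1-\chi_w)\,dw .
\]
By \eqref{e:kinetic}, the total variation of $\dv X_i$ on $B_R(z)$ is at most $C\eps^{-2}|\mu|(B_R(z)\times(v-\eps,v+\eps))$.

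For \eqref{e:B}, write $X_i=(\rho_i,q_i)$. Then \eqref{e:cones} holds with $V=f'(v)$ and $\kappa=c\eps$, where $c$ and $\Lambda$ depend only on $f$ restricted to $[-A-1,A+1]$. Moreover $\rho_1\rho_2=0$, because $\rho_1>0$ forces $u>v$ and $\rho_2>0$ forces $u<v$.

For \eqref{e:E}, use orthonormal coordinates with $t$-axis $e^{iv}$ and $x$-axis $ie^{iv}$, and let $(\rho_i,q_i)$ be the components of $X_i$. Then \eqref{e:cones} holds with $V=0$, $\kappa=\eps/2$ and $\Lambda=2$. If $\rho_1\rho_2>0$, there are $v-\eps<w_2<w_1<v+\eps$ with $m\cdot e^{iw_1}>0\ge m\cdot e^{iw_2}$. This gives $\angle(m,ie^{iv})\le\eps$. Exchanging $\psi_+$ with $\psi_-$ and reversing the $x$-axis gives the same conclusions with $-ie^{iv}$. We choose the option which realizes $\mathcal O$.

In all cases $\rho_1\ge\frac12$ on the set defining $d^1$, and $\rho_2\ge\frac12$ on the set defining $d^0$. Now apply Theorem \ref{t:interaction} with $r=\kappa R/C_1$.
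\end{proof}

\section{Proof of Theorem \ref{t:graph}}

Let $\eps_j$ be given by Lemma \ref{l:sequences}(a), and set
\[
R_j=2^{-j},\qquad r_j=c_*\eps_jR_j,\qquad Q_j(z,v)=B_{R_j}(z)\times(v-\eps_j,v+\eps_j).
\]
The first lemma controls the main term in \eqref{e:cylinder}. Its proof works because the cylinders form a nested family with a single parameter.

\begin{lemma}\label{l:covering}
For $\nu\times\mathcal L^1$-a.e.\ $(z,v)\in\Omega\times I$ we have $|\mu|(Q_j(z,v))=o(\eps_j^3R_j)$.
\end{lemma}

\begin{proof}
Fix $\theta>0$. Call a cylinder of index $j$ \emph{heavy} if its center is in $\operatorname{spt}\nu\times I$ and its $|\mu|$ measure exceeds $\theta\eps_j^3R_j$. Let $G$ be the set of centers of heavy cylinders of arbitrarily large index. For $j_0$ large, all heavy cylinders of index $j\geq j_0$ lie in a fixed compact set $F\subset\Omega\times\R$.

For $j=j_0,j_0+1,\dots$ in turn, select a maximal family of heavy cylinders of index $j$ which are disjoint from each other and from those already selected. Each point of $G$ is the center of a heavy cylinder which meets a selected one of equal or smaller index. As $R_j$ and $\eps_j$ are nonincreasing, $G$ is covered by the selected cylinders with both factors doubled. By \eqref{e:Frostman}, a doubled cylinder of index $j$ has $\nu\times\mathcal L^1$ measure at most $4\eps_jh(2R_j)$. Hence
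\[
(\nu\times\mathcal L^1)(G)\le\frac4\theta\,|\mu|(F)\,\sup_{j\ge j_0}\frac{h(2R_j)}{\eps_j^2R_j}.
\]
The right side tends to $0$ as $j_0\to\infty$. We conclude by letting $\theta\downarrow0$ along a sequence.
\end{proof}

The term $\mathcal O$ is present because a vortex can focus the characteristics of \eqref{e:E} without producing entropy. The second lemma disposes of it at points where $m$ oscillates little. Its proof is in Appendix \ref{a:DeGiorgi}.

\begin{lemma}\label{l:far}
There is a universal $c_1>0$ with the following property. Let $m$ be a finite entropy solution of \eqref{e:E}, $B_{2R}(z)\Subset\Omega$ and $\bar m\in\mathbb S^1$. If $|B_{2R}(z)\cap\{\angle(m,\bar m)>\frac\pi8\}|\le c_1R^2$, then
\[
\big|B_R(z)\cap\{\angle(m,\bar m)>\tfrac\pi4\}\big|\le R\,|\mu|\big(B_{2R}(z)\times[0,2\pi)\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:graph}]
Let $d_j^0,d_j^1,\mathcal O_j$ be the quantities of Corollary \ref{c:cylinder} for $R=R_j$ and $\eps=\eps_j$. They are functions of $(z,v)$. We first claim that
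\begin{equation}\label{e:overlap}
\mathcal O_j=o(\eps_j^2R_j^2)\qquad\text{for $\nu$-a.e.\ $z$ and every $v$.}
\end{equation}
Only \eqref{e:E} needs an argument. Since $h(r)=o(r)$, the measure $\nu$ vanishes on sets of $\sigma$-finite length. So the limit in \eqref{e:VMO} is zero for $\nu$-a.e.\ $z$. At such a point and for large $j$, the hypothesis of Lemma \ref{l:far} holds with $R=R_j$ and with $\bar m_j$ the normalized average of $m$ on $B_{2R_j}(z)$. One of the two points $\pm ie^{iv}$ is at distance at least $\pi/2$ from $\bar m_j$. Thus, as soon as $\eps_j<\pi/4$,
\[
\mathcal O_j\le R_j\,|\mu|\big(B_{2R_j}(z)\times[0,2\pi)\big).
\]
By the differentiation theorem for Radon measures \cite[Chapter 2]{Mat} and \eqref{e:Frostman}, the right side is $O(R_jh(2R_j))$ for $\nu$-a.e.\ $z$. This proves \eqref{e:overlap}.

Corollary \ref{c:cylinder}, Lemma \ref{l:covering} and \eqref{e:overlap} give
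\begin{equation}\label{e:min}
\min\{d_j^0,d_j^1\}\to0\qquad\text{for $\nu\times\mathcal L^1$-a.e.\ }(z,v).
\end{equation}
Next, at any given point of $\Omega$, the levels $v\in I$ for which $w\mapsto\chi_w$ is not constant on $(v-\eps_j,v+\eps_j)$ have measure at most $4\eps_j$. Hence, for every $z$,
\[
\int_I(1-d_j^0-d_j^1)\,dv\le4\eps_j .
\]
Since $\sum\eps_j<\infty$, we get $d_j^0+d_j^1\to1$ for a.e.\ $v$. The average $d_j=\fint_{B_{r_j}(z)}\chi_v$ lies between $d_j^1$ and $1-d_j^0$. So \eqref{e:min} yields $\min\{d_j,1-d_j\}\to0$ for a.e.\ $(z,v)$.

Finally, the ratios $r_j/r_{j+1}$ are bounded, so $d_{j+1}\le Cd_j$ and $1-d_{j+1}\le C(1-d_j)$. The sequence $d_j$ therefore cannot pass in one step from a small neighborhood of $0$ to a small neighborhood of $1$, or conversely. It converges to $0$ or to $1$. The bound on $r_j/r_{j+1}$ extends the convergence to all radii.
\end{proof}

\section{Intermittent superpositions of tents}\label{s:tents}

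We turn to the examples, starting with \eqref{e:B}. A \emph{state} is a number in $[-\frac12,\frac12]$. Fix $0<c_0\le1\le C_0$ and $\Lambda$ such that $c_0\le f''\le C_0$ and $|f'|\le\Lambda$ on this interval. For states $a\neq b$ let
\[
\ell_a(t,x)=ax-f(a)t,\qquad s(a,b)=\frac{f(b)-f(a)}{b-a}.
\]
A continuous function $\phi$ on $\R^2$ is \emph{polyhedral} if the plane splits into finitely many polygons, possibly unbounded, on each of which $\phi-\ell_a$ is constant for some state $a$. Then $u=\partial_x\phi$ satisfies $\partial_t\phi=-f(u)$, so it solves \eqref{e:B}. Its jumps between states $a$ and $b$ lie on lines of slope $dx/dt=s(a,b)$. We set
\[
\mathcal E(\phi,U)=\int_{J_u\cap U}|u^+-u^-|^3\,d\H^1 .
\]
Along a jump between $a<b$, the left side of \eqref{e:kinetic} has density $\pm(f'(v)-s(a,b))\mathbf 1_{(a,b)}(v)$ with respect to $dt\,dv$. This is the $v$-derivative of
\[
\pm\big(f(v)-f(a)-s(a,b)(v-a)\big)\mathbf 1_{(a,b)}(v),
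\]
a continuous function bounded by $C_0(b-a)^2$. Hence $u$ is a finite entropy solution, with
\begin{equation}\label{e:cost}
|\mu|(U\times\R)\le C_0\,\mathcal E(\phi,U)\qquad\text{for every bounded open $U$.}
\end{equation}

By strict convexity, a constant solution has no compactly supported perturbation of $\phi$. A shock has many, and we shall use them to replace it by a row of shorter and slightly tilted shocks. The resulting picture is the venetian blind of Besicovitch. Iterated shock patterns were used in \cite{ADM,DW} to limit the regularity of solutions.

\begin{definition}\label{d:cell}
Let $\gamma=c_0/16$. The \emph{cell} with center $z_0=(t_0,x_0)$, size $\tau$ and states $a<b$ is the parallelogram
\[
P=\big\{|t-t_0|<2\tau,\quad |x-x_0-s(a,b)(t-t_0)|<\gamma(b-a)\tau\big\}.
\]
Its \emph{core} $P^-$ is the closed parallelogram obtained by replacing the two bounds with $\frac32\tau$ and $\frac12\gamma(b-a)\tau$. We say that $\phi$ has a \emph{valley} on $P$ if $\phi-\max\{\ell_a,\ell_b\}(\cdot-z_0)$ is constant on $P$. It has a \emph{ridge} if the same holds with the minimum.
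\end{definition}

\begin{proposition}\label{p:tents}
There are an integer $M\ge3$ and a constant $C$, depending only on $c_0,C_0,\Lambda$, with the following property. Let $\phi$ be polyhedral, with a valley or a ridge on the cell $P$ of Definition \ref{d:cell}, and put $\delta=b-a$. Let $n\in\{M,2M\}$, and let $a'<b'$ be states with
\begin{equation}\label{e:move}
\tfrac12\delta\le b'-a'\le\delta\qquad\text{and either}\qquad a'=a+\tfrac34\delta\quad\text{or}\quad b'=a+\tfrac14\delta .
\end{equation}
For $i=1,\dots,n$, let $z_i$ be the point of the line through $z_0$ with slope $s(a,b)$ whose time coordinate is
\begin{equation}\label{e:centers}
t_i=t_0-\tau+(2i-1)\tau/n .
\end{equation}
Let $P_i$ be the cell with center $z_i$, size $\tau/M$ and states $a',b'$. Then the $P_i$ are pairwise disjoint subsets of $P^-$, and there is a polyhedral function $\phi'$ such that
\begin{itemize}
\item[(i)] $\phi'=\phi$ outside $P^-$;
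\item[(ii)] $\phi'$ has a valley or a ridge on each $P_i$;
\item[(iii)] $\mathcal E(\phi',P)\le C\delta^3\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
Replacing $\phi$ with $-\phi(2z_0-\cdot)$ exchanges valleys and ridges, keeps the states, and permutes the $P_i$. So we assume that $\phi$ has a valley.

\smallskip
\emph{Normalization.} Write $s=s(a,b)$ and $\tau'=\tau/M$, and change variables by
\[
t-t_0=\tau'\hat t,\qquad x-x_0=s(t-t_0)+\delta\tau'\hat x,\qquad w=a+\delta\hat w,\qquad
\hat f(\hat w)=\frac{f(w)-f(a)-s(w-a)}{\delta^2}.
\]
Then $(\ell_w-\ell_a)(z-z_0)=\delta^2\tau'\big(\hat w\hat x-\hat f(\hat w)\hat t\,\big)$ and $c_0\le\hat f''\le C_0$. Cells for $f$ become cells for $\hat f$. We subtract $\phi(z_0)+\ell_a(\cdot-z_0)$ from $\phi$, divide by $\delta^2\tau'$, and drop the hats. We now have
\[
a=0,\quad b=1,\quad f(0)=f(1)=0,\quad P=\{|t|<2M,\ |x|<\gamma M\},\quad \phi=x_+\text{ on }P .
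\]
The centers are $z_i=(t_i,0)$, with $|t_i|<M$ and $|t_i-t_k|\ge1$ for $i\ne k$.

One of the new states, call it $\alpha$, equals $\frac14$ or $\frac34$. The other, $\beta$, lies in $[-\frac34,-\frac14]\cup[\frac54,\frac74]$, and $\frac12\le|\beta-\alpha|\le1$. Since $f(w)=\frac12f''(\omega)\,w(w-1)$ for some intermediate point $\omega$,
\begin{equation}\label{e:signs}
-C_0\le f(\alpha)\le-\gamma,\qquad \gamma\le f(\beta)\le C_0 .
\end{equation}
In particular $s'=s(\alpha,\beta)$ satisfies $|s'|\le4C_0$, and
\[
P_i=\{|t-t_i|<2,\ |x-s'(t-t_i)|<\gamma|\beta-\alpha|\}.
\]
We define the tents
\[
T_i(z)=30C_0+\min\{\ell_\alpha,\ell_\beta\}(z-z_i),
\]
and set $\phi'=\max\{\phi,T_1,\dots,T_n\}$ on $P$ and $\phi'=\phi$ elsewhere.

\smallskip
\emph{The tents are localized.} We claim that, for some $c_2=c_2(c_0,C_0)>0$,
\begin{equation}\label{e:coercive}
\min\{\ell_\alpha,\ell_\beta\}(t,x)-x_+\le-c_2(|t|+|x|).
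\end{equation}
Choose $\vartheta$ with $\vartheta f(\alpha)+(1-\vartheta)f(\beta)=0$. By \eqref{e:signs}, both $\vartheta$ and $1-\vartheta$ are at least $\gamma/(2C_0)$. Let $w=\vartheta\alpha+(1-\vartheta)\beta$. Uniform convexity gives $f(w)\le-\frac{c_0}8\vartheta(1-\vartheta)$. Hence $w(1-w)\ge c$ for some $c=c(c_0,C_0)>0$. As $\vartheta\ell_\alpha+(1-\vartheta)\ell_\beta=wx$, the left side of \eqref{e:coercive} is at most $wx-x_+\le-c|x|$. By \eqref{e:signs} it is also at most $2|x|-\gamma|t|$: use $\ell_\beta$ for $t\ge0$ and $\ell_\alpha$ for $t\le0$. A convex combination of these two bounds gives \eqref{e:coercive}.

Fix an integer $M\ge\max\{3,\,60C_0/(\gamma c_2)\}$. Then
\[
\{T_i\ge x_+\}\subset\{|t-t_i|+|x|\le\tfrac12\gamma M\}\subset P^- .
\]
So $\phi'$ is polyhedral and satisfies (i).

\smallskip
\emph{Each tent is the largest function on its own cell.} On $P_i$ we have $|x|<8C_0+1$, and therefore
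\[
T_i-x_+\ge30C_0-3|x|-C_0|t-t_i|>0 .
\]
In particular $P_i\subset P^-$. For $k\ne i$ and $w\in\{\alpha,\beta\}$,
\[
\ell_w(z-z_k)=\ell_w(z-z_i)+f(w)(t_k-t_i).
\]
By \eqref{e:signs}, the last term is at most $-\gamma$ for one of the two values of $w$. Thus, on $P_i$,
\[
T_k\le T_i+|\ell_\alpha-\ell_\beta|(z-z_i)-\gamma=T_i+|\beta-\alpha|\,|x-s'(t-t_i)|-\gamma<T_i .
\]
This shows that the $P_i$ are disjoint and that $\phi'=T_i$ on $P_i$, which proves (ii).

\smallskip
\emph{The cost.} Return to the original variables. On $P$ the function $\phi'$ is pieced together from at most $4M+2$ affine functions, with states $a,b,a',b'$. Its jumps have size at most $2\delta$ and lie on at most $(4M+2)^2$ lines. Each line meets $P$ in a segment of length at most $4\tau(1+\Lambda)$. This gives (iii).
\end{proof}

\section{Proof of Theorem \ref{t:lower}}\label{s:lower}

Let $M$ be as in Proposition \ref{p:tents}, and let $L_j,\delta_j$ be given by Lemma \ref{l:sequences}(b). Set $\tau_j=M^{-j}$ and $n_j=ML_{j+1}/L_j\in\{M,2M\}$.

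\subsection{The solution}
We choose states $a_j<b_j$ with $b_j-a_j=\delta_j$, starting from $a_0=-b_0$, so that consecutive pairs are related by \eqref{e:move}. The two options in \eqref{e:move} move the midpoint of the pair up or down, by an amount between $\frac12\delta_j$ and $\frac34\delta_j$. We move up until the midpoint exceeds $\frac14$, then down until it is below $-\frac14$, and so on. Each phase ends because $\sum\delta_j=\infty$. All states stay in $[-\frac12,\frac12]$ because $\delta_j\le\frac1{16}$. Since $\delta_j\to0$,
\begin{equation}\label{e:sweep}
\text{every $v\in[-\tfrac14,\tfrac14]$ is a limit point of the sequence $(a_j)$.}
\end{equation}

Let $\phi_0=\max\{\ell_{a_0},\ell_{b_0}\}$, and let $\mathcal P_0$ consist of the cell with center $0$, size $1$ and states $a_0,b_0$. Given $\phi_j$ and $\mathcal P_j$, apply Proposition \ref{p:tents} with $n=n_j$ in every cell of $\mathcal P_j$. This produces $\phi_{j+1}$ and $\mathcal P_{j+1}$. The family $\mathcal P_j$ consists of $M^jL_j$ disjoint cells of size $\tau_j$ and states $a_j,b_j$. Define
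\[
K_j=\bigcup_{P\in\mathcal P_j}P^-,\qquad K=\bigcap_jK_j .
\]
The compact sets $K_j$ decrease, and $|K_j|\le8L_jM^{-j}\le8(2/M)^j\to0$.

For $k\ge j$ we have $\phi_k=\phi_j$ outside $K_j$. The $\phi_j$ are uniformly Lipschitz, so they converge in $W^{1,3}_{\rm loc}$ to a function $\phi$. The derivative $u=\partial_x\phi$ solves \eqref{e:B} and equals $\partial_x\phi_j$ outside $K_j$. By (iii), for every disc $U$,
\begin{equation}\label{e:total}
\sup_k\mathcal E(\phi_k,U)\le\mathcal E(\phi_0,U)+C\sum_jL_j\delta_j^3<\infty .
\end{equation}
By \eqref{e:cost}, a subsequence of the kinetic measures of $\partial_x\phi_k$ converges weakly$^*$. Passing to the limit in \eqref{e:kinetic} shows that $u$ is a finite entropy solution.

\subsection{Behavior at the points of $K$}
Let $z\in K$ and let $P\in\mathcal P_j$ be the cell with $z\in P^-$. Put
\[
\varrho_j=\frac{\gamma\delta_j\tau_j}{4(1+\Lambda)} .
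\]
Denote by $y$ the transversal coordinate $x-x_0-s(a_j,b_j)(t-t_0)$ of $P$. On a ball of radius $\varrho_j$, the coordinate $t$ differs from its value at the center by less than $\frac14\tau_j$, and $y$ by less than $\frac14\gamma\delta_j\tau_j$. Hence
\begin{equation}\label{e:inside}
B_{\varrho_j}(z)\subset P .
\end{equation}
Let $z'$ be the point with the same time coordinate as $z$ and with $y=\frac34\gamma\delta_j\tau_j$. For the same reason $B_{\varrho_j}(z')\subset P\setminus P^-$, so $u\in\{a_j,b_j\}$ a.e.\ on this ball. Moreover $B_{\varrho_j}(z')\subset B_{2\gamma\delta_j\tau_j}(z)$, and it fills a fraction of the larger ball which does not depend on $j$.

By \eqref{e:sweep}, every $v\in[-\frac14,\frac14]$ thus has the following property: for each $\theta>0$, the set $\{|u-v|<\theta\}$ has positive upper density at $z$. At a Lebesgue point or a jump point, at most two values $v$ have this property. So $K$ contains no point of either kind.

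\subsection{The size of $K$}
Starting from $\mathcal P_0$, choose at each step $j$ one of the $n_j$ subcells, uniformly and independently. The chosen cells shrink to a point of $K$. Let $\nu$ be its law. Each cell of $\mathcal P_k$ has measure $\tau_k/L_k$.

Condition on the point lying in a given $P\in\mathcal P_k$. By \eqref{e:centers}, its time coordinate is that of the center of $P$ plus $\sum_{j\ge k}\zeta_j$. Here the $\zeta_j$ are independent, and $\zeta_j$ is uniform on $\{-\tau_j+(2i-1)\tau_j/n_j:1\le i\le n_j\}$. We can write $\zeta_j=\zeta_j'+\zeta_j''$ with all summands independent, where
\begin{itemize}
\item $\zeta_j'$ is uniform on $\{-\tau_j+(2i-1)\tau_{j+1}:1\le i\le M\}$;
\item $\zeta_j''=0$ if $n_j=M$, and $\zeta_j''$ is uniform on $\{\pm\frac12\tau_{j+1}\}$ if $n_j=2M$.
\end{itemize}
By the expansion in base $M$, the sum $\sum_{j\ge k}\zeta_j'$ is uniformly distributed on $[-\tau_k,\tau_k]$. So the conditional law of the time coordinate has density at most $1/(2\tau_k)$.

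Let $z\in K$ and $\varrho_{k+1}<r\le\varrho_k$. By \eqref{e:inside},
\[
\nu(B_r(z))\le\frac{\tau_k}{L_k}\cdot\frac{2r}{2\tau_k}=\frac r{L_k}\le Cr\,g(\tau_k)^2 .
\]
Since $\delta_k\ge2^{-k}\delta_0$, we have $r\ge\tau_k^4$ for $k$ large. Hence $g(\tau_k)\le C_g^2\,g(r)$ and $\nu(B_r(z))\le Ch(r)$. The mass distribution principle gives $\H^h(K)>0$. This proves Theorem \ref{t:lower} for \eqref{e:B}.

\subsection{The eikonal equation}
Carry out the construction with a flux such that $f(u)=-\sqrt{1-u^2}$ on $[-\frac12,\frac12]$. Then $m=\nabla^\perp\phi=(u,f(u))$ solves \eqref{e:E}. It has the same Lebesgue points and jump points as $u$.

Let $\Phi$ be an entropy and write $\Phi(w,f(w))=(\eta(w),q(w))$ for $|w|\le\frac12$. The definition of entropy says that $q'=f'\eta'$. Extend $\eta'$ to a function in $C^1_c(\R)$ and test \eqref{e:kinetic} for $u$ with it. We obtain
\[
\dv\Phi(m)=-\int\eta''(v)\,\mu(\cdot,dv),
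\]
which is a locally finite measure. By Theorem \ref{t:GL}, $m$ is a finite entropy solution.

Finally, Theorem \ref{t:recovery} applies to each $\phi_k$ on any disc. By \eqref{e:total}, the resulting energy bounds do not depend on $k$. Since $\phi_k\to\phi$ in $W^{1,3}$, a diagonal argument produces the required $\phi_\lambda$. \qed

\appendix

\section{Proof of Lemma \ref{l:far}}\label{a:DeGiorgi}

We use an iteration in the style of De Giorgi; for this method in the setting of conservation laws see \cite{Sil}. Let $Y_i=(\rho_i,q_i)$, $i=1,2$, be bounded vector fields with compact support, such that $\rho_i\ge0$ and $\sigma_i=\dv Y_i$ is a finite measure. Then
\begin{equation}\label{e:wedge}
\Big|\int Y_1\wedge Y_2\Big|\le2\,|\sigma_1|(\R^2)\,|\sigma_2|(\R^2).
\end{equation}
By mollification it suffices to prove this for smooth fields. For these, $\int\rho_i(t,x)\,dx\le|\sigma_i|(\R^2)$ for all $t$. With the convention of Section 3 on the variables $x$ and $y$,
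\[
\frac d{dt}\iint_{x<y}\rho_1\rho_2\,dx\,dy=\int Y_1\wedge Y_2\,(t,x)\,dx+\iint_{x<y}(\sigma_1\rho_2+\rho_1\sigma_2)\,dx\,dy .
\]
Integrating in $t$ gives \eqref{e:wedge}.

After a translation, a rotation and a dilation we may assume $z=0$, $R=1$ and $\bar m=1$. Write $m=e^{i\vartheta}$ with $\vartheta\in(-\pi,\pi]$, and set
\begin{gather*}
S=|\mu|(B_2\times[0,2\pi)),\qquad \varrho_k=1+2^{-k},\qquad \omega_k=\tfrac\pi4-\tfrac\pi82^{-k},\\
A_k=|B_{\varrho_k}\cap\{|\vartheta|>\omega_k\}| .
\end{gather*}
We have $A_0\le c_1$, and it suffices to show that $\inf_kA_k\le S$.

Fix $k$ and let $\Delta=(\omega_{k+1}-\omega_k)/3$. Take smooth $\psi_1,\psi_2\ge0$ with integral $1$ and $|\psi_i'|\le C4^k$, supported respectively in
\[
\tfrac\pi2+\omega_k+(0,\Delta)\qquad\text{and}\qquad\tfrac\pi2+\omega_k+(2\Delta,3\Delta).
\]
The fields $X_i=\int\psi_i(v)e^{iv}\chi_v\,dv$ have the following properties.
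\begin{itemize}
\item They satisfy $|X_i|\le1$ and vanish where $|\vartheta|\le\omega_k$.
\item Their components along $e^{i(\pi/2+\omega_k)}$, which we take as the $t$-axis, are nonnegative.
\item The product $X_1\wedge X_2=\iint\psi_1(v)\psi_2(w)\sin(w-v)\,\chi_v\chi_w\,dv\,dw$ is nonnegative. It is at least $\sin\Delta$ where $\vartheta>\omega_{k+1}$.
\end{itemize}
Let $\zeta$ be a cut-off between $B_{\varrho_{k+1}}$ and $B_{\varrho_k}$ with $|\nabla\zeta|\le C2^k$. By \eqref{e:kinetic}, the total variation of $\dv(\zeta X_i)$ is at most $C4^k(A_k+S)$. Applying \eqref{e:wedge} to $Y_i=\zeta X_i$, we get
\[
|B_{\varrho_{k+1}}\cap\{\vartheta>\omega_{k+1}\}|\le C\,32^k(A_k+S)^2 .
\]
The set $\{\vartheta<-\omega_{k+1}\}$ is treated symmetrically.

Suppose that $A_k>S$ for all $k$. Then $A_{k+1}\le C'32^kA_k^2$ with $C'$ universal. If $c_1=1/(32C')$, induction gives $A_k\le32^{-k}A_0$. So $\inf_kA_k\le S$ in every case. \qed

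\section{Proof of Lemma \ref{l:sequences}}\label{a:sequences}

\subsection{Proof of (a)}
The sequence $e_j=g(2^{-j})$, $j\ge1$, is nonincreasing and summable, and $e_j\le C_ge_{j+1}$. In particular $je_j\to0$. We can therefore choose $j_1<j_2<\cdots$ with $\sum_{j\ge1}e_{\max\{j,j_n\}}\le2^{-n}$. Set
\[
\eps_j=\sum_{n\ge1}e_{\max\{j,j_n\}} .
\]
This sequence is nonincreasing, its sum is at most $1$, and $\eps_j\le C_g\eps_{j+1}$. For $j\ge j_n$ we have $\eps_j\ge ne_j$. Hence $h(2^{1-j})=2^{1-j}e_{j-1}^2=o(2^{-j}\eps_j^2)$.

\subsection{Proof of (b)}
Now let $e_j=g(M^{-j})$. This sequence is nonincreasing and not summable, and $e_j\le C_ge_{2j}$. For $j=(1+\vartheta)2^k$, with $0\le\vartheta\le1$, put $e_j'=e_{2^k}^{1-\vartheta}e_{2^{k+1}}^{\vartheta}$. Then $e_j'$ is nonincreasing and comparable to $e_j$, and $e_j'/e_{j+1}'\to1$. For $j_0$ large, the sequence $g_j=e'_{\max\{j,j_0\}}/e'_{j_0}$ is comparable to $e_j$ and satisfies
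\[
g_0=1,\qquad g_{j+1}\le g_j\le\sqrt2\,g_{j+1}.
\]
Let $L_j$ be the largest power of $2$ not exceeding $g_j^{-2}$. It has the required properties. Next set
\[
S_j=3+\sum_{i\le j}g_i,\qquad \delta_j=\frac{g_j}{4S_j}.
\]
Then $\delta_0=\frac1{16}$ and $1\le\delta_j/\delta_{j+1}\le\frac54\sqrt2<2$. Since $S_j\to\infty$, we have $\delta_j\to0$. By the Abel--Dini theorem, $\sum g_j/S_j=\infty$ and $\sum g_j/S_j^3<\infty$. The first relation gives $\sum\delta_j=\infty$, and the second gives $\sum L_j\delta_j^3<\infty$. \qed

\end{document}
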